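# Mapping class groups are neither Helly nor Garside

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a surface of genus at least three does not act properly and cocompactly on any injective metric space. This remains true after passing to a subgroup of finite index and taking a direct product with any group. In particular these groups are neither Helly nor Garside, as suspected by Haettel–Hoda–Petyt and by Paris respectively. Apart from one case in genus two, we also determine which mapping class groups are virtually direct factors of Garside groups.

## 1. Introduction

Let $S$ be a connected oriented surface of finite type and genus $g$. Let $n$ be its total number of punctures and boundary components. Mapping classes fix the boundary pointwise.

Krammer [Kr] introduced the braid group of $\mathbb Z^n$ as a step towards a larger problem: extending Garside's theory from braid groups to the mapping class groups $\operatorname{Mod}(S)$. We show that, with finitely many simple elements, this is impossible outside a short list of surfaces. In genus at least three, even the geometry that Garside structures provide cannot exist.

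A metric space is *injective* if every family of closed balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ has a common point. A connected graph is *Helly* if its vertex set has this property for integer radii. An isometric action is *geometric* if it is metrically proper and cocompact. A group is *Helly*, respectively *injective*, if it acts geometrically on a Helly graph, respectively an injective space. It is *coarsely injective* if it acts properly and coboundedly on an injective space.

We define *weakly Garside* groups in §5. They include Garside groups, vertex groups of Garside groupoids of finite type, and their subgroups of finite index. By Huang–Osajda [HO] and Chalopin–Chepoi–Genevois–Hirai–Osajda [CCGHO],

$$\text{weakly Garside}\Rightarrow\text{Helly}\Rightarrow\text{injective}\Rightarrow\text{coarsely injective}.$$

### Previous results

Mapping class groups are automatic (Mosher [Mo]), and biautomatic by a preprint of Hamenstädt [Ha]. Paris [Pa, §2] wrote that he did not believe them to be Garside groups. Haettel–Huang [HH] showed that many groups become Garside after multiplication by $\mathbb Z$, so a satisfactory obstruction has to survive direct products.

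Haettel, Hoda and Petyt [HHP] proved that mapping class groups are coarsely injective, and wrote: "we suspect that mapping class groups are not Helly groups." In genus at least three they are not CAT(0) groups, by Kapovich–Leeb [KL] and Bridson [Br]. Those proofs use the splitting of minimal sets in CAT(0) spaces, which is not available in injective spaces. Hoda [Ho] determined which crystallographic groups are Helly. Hughes–Valiunas [HV] constructed an injective, hierarchically hyperbolic group that is not biautomatic, and hence not Helly.

### New results

Throughout, $G_0$ denotes a subgroup of finite index in $\operatorname{Mod}(S)$.

**Theorem A.** *Suppose $g\ge3$, or $g=2$ and $n\ge3$. Then $G_0\times K$ is not injective, for any $G_0$ and any group $K$. The mapping class group of the closed surface of genus two is not injective either.*

Since $\mathrm{SL}_2(\mathbb Z)$ acts geometrically on a tree, **the mapping class group of a closed surface of genus $g$ is Helly if and only if $g\le1$.** Theorem A also shows that "cobounded" cannot be improved to "cocompact" in the theorem of [HHP]. I know of no earlier example of a coarsely injective group that is not injective.

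**Theorem B.** *Suppose $(g,n)\ne(2,1)$. The following are equivalent.*

1. *Some product $G_0\times K$ is weakly Garside.*
2. *Some product $G_0\times\mathbb Z$ embeds with finite index in a Garside group.*
3. *$g=0$, or $g=1$ and $n\le3$, or $(g,n)=(2,0)$.*

The new implication is (1)⇒(3). We also obtain a general substitute for the CAT(0) splitting theorem. An element $u$ of a finitely generated group is *Morse* if $\langle u\rangle$ is an infinite quasi-geodesic, and quasi-geodesics with endpoints on $\langle u\rangle$ stay within a distance of it that depends only on their constants.

**Theorem C.** *Let $G$ be an injective group and $A\cong\mathbb Z^k$ a central subgroup such that $G/A$ contains a Morse element. Then the kernel of $A\to H_1(G;\mathbb R)$ has rank at most one.*

I do not settle the case $(g,n)=(2,1)$ of Theorem B. The results do not concern structures with infinitely many simple elements, or Krammer's question whether mapping class groups embed in the braid group of $\mathbb Z^n$.

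### Method

Translation length defines a norm on each free abelian subgroup. For the twist group of a pants decomposition, the dual unit ball is a cross-polytope (§2). When such a group is enlarged, a vertex of its dual ball either extends to a homomorphism on the centralizer or expands in every new direction (§3).

Dehn twists in higher genus are killed by homomorphisms from their centralizers to $\mathbb R$, as in the CAT(0) obstruction of Mess, Kapovich–Leeb and Bridson. So some vertex must expand. A Garside element also produces an expanding vertex (§5).

On pants decompositions this vertex expands to a simplex. Commutators in free subgroups perform Steiner symmetrizations on such simplices, which constrains their edges (§4). The constraints are inconsistent on a four-holed torus (§6).

## 2. Flats in injective groups

In §§2–4, a group $G$ acts geometrically on an injective space $X$. Thus $X$ is proper and geodesic. Write $\tau(h)=\lim d(x,h^nx)/n$ for translation length and $C(K)$ for the centralizer of $K$ in $G$. A *flat* is a finitely generated free abelian subgroup of $G$.

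We use two published facts.

* A group of isometries of an injective space with bounded orbits has a nonempty injective fixed point set [La, Proposition 1.2].
* A finite-dimensional injective normed space is linearly isometric to $\ell_\infty^k$ [Na].

**Lemma 2.1.** *Let $K$ act isometrically on a metric space $Z$ and on $X$. Let $\phi:Z\to X$ be equivariant, with $d(\phi u,\phi u')\le d(u,u')+2c$ for some $c\ge0$. The equivariant $1$-Lipschitz maps $Z\to X$ at finite distance from $\phi$ form a nonempty injective space in the supremum metric.*

*Proof.* Suppose we are given triples $(u_i,x_i,r_i)\in Z\times X\times[0,\infty)$ with
$$d(x_i,x_j)\le r_i+r_j+d(u_i,u_j).$$
Then there is a $1$-Lipschitz map $\psi$ with $d(\psi u_i,x_i)\le r_i$ for all $i$. Indeed, well-order $Z$, and choose $\psi u$ in all the balls $B(x_i,r_i+d(u,u_i))$ and all the balls $B(\psi u',d(u,u'))$ with $u'<u$. The pairwise conditions follow from the triangle inequality.

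Let $\mathcal L$ be the space of all $1$-Lipschitz maps at finite distance from $\phi$. The triples $(u,\phi u,c)$ show that $\mathcal L$ is nonempty. Given balls $B(\psi_i,r_i)$ in $\mathcal L$, the triples $(u,\psi_iu,r_i)$ show that $\mathcal L$ is injective. The group $K$ acts on $\mathcal L$ by conjugation and preserves the distance to $\phi$. Lang's fixed point theorem finishes the proof. ∎

Part (b) below is a form of the flat torus theorem; compare [DL].

**Lemma 2.2.** *(a) If $K\le G$ is finitely generated, then $C(K)$ acts geometrically on an injective space with unchanged translation lengths.*

*(b) If $A$ is a flat, then $\tau|_A$ extends to a norm $\|\cdot\|$ on $V_A=A\otimes\mathbb R$. The $A$-equivariant $1$-Lipschitz maps $V_A\to X$ are isometric embeddings and form a nonempty injective space $X_A$. The group $C(A)$ acts geometrically on $X_A$ with unchanged translation lengths.*

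*Proof.* Fix generators $k_1,\dots,k_r$ of $K$, and let $X(R)$ be the set of points moved at most $R$ by each $k_i$. Then $C(K)$ acts cocompactly on $X(R)$. To see this, write $x\in X(R)$ as $hy$ with $y$ in a fixed compact set. The tuple $(h^{-1}k_ih)_i$ takes finitely many values, and it determines the coset $C(K)h$.

(a) Apply Lemma 2.1 to the inclusion of an orbit $Ko$. Evaluation at $o$ identifies the resulting injective space isometrically with a closed $C(K)$-invariant subset of some $X(R)$.

(b) Take $K=A$. The function $\tau$ is homogeneous and subadditive on $A$, so it extends to a seminorm on $V_A$. Fix an auxiliary norm $|\cdot|$. For each $\varepsilon>0$ there is $c_\varepsilon$ such that
$$d(o,ao)\le\tau(a)+\varepsilon|a|+c_\varepsilon\qquad(a\in A).$$
To prove this, choose finitely many $a_i\in A$ with $\eta$-dense directions. Replace them by multiples so that $d(o,a_io)\le\tau(a_i)+\eta|a_i|$. Every $a$ is a multiple of some $a_i$ plus an error of size $O(\eta|a|)+O(1)$. Taking $\eta$ small gives the inequality.

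Apply Lemma 2.1 to $a\mapsto\lfloor a\rfloor o$, where the integer part is taken in a basis of $A$. This gives an equivariant map $\psi_\varepsilon:V_A\to X$ that is $1$-Lipschitz for $\tau+\varepsilon|\cdot|$. For $\varepsilon\le1$ the points $\psi_\varepsilon(0)$ lie in a fixed $X(R)$. After composing with elements of $C(A)$, they lie in a compact set. Arzelà–Ascoli gives an equivariant limit $\psi$ that is $1$-Lipschitz for $\tau$.

By properness, only finitely many $a\in A$ have $\tau(a)\le1$. Minkowski's theorem then shows that $\tau$ vanishes on no line, so it is a norm.

Any two equivariant $1$-Lipschitz maps are at finite distance, so $X_A$ is injective by Lemma 2.1. Each $\psi\in X_A$ satisfies $d(\psi(u),\psi(u+a))\ge\tau(a)$ for $a\in A$. It is therefore isometric on lines of rational direction, and by continuity everywhere.

Finally, evaluation at $0$ maps $X_A$ into some $X(R)$. It is $C(A)$-equivariant and changes distances by a bounded amount. Preimages of compact sets are compact, by Arzelà–Ascoli. The last assertion follows. ∎

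The vector space $V_A$ acts isometrically on $X_A$ by $(x+a)(u)=x(u+a)$. This action extends that of $A$, commutes with $C(A)$, and satisfies $d(x,x+a)=\|a\|$.

Let $D_A\subset\operatorname{Hom}(A,\mathbb R)$ be the dual unit ball. For flats $A\le B$, restriction $D_B\to D_A$ is onto by Hahn–Banach. The next argument follows Hoda [Ho].

**Corollary 2.3.** *If $A$ has finite index in $C(A)$, then $D_A$ is a cross-polytope, that is, the convex hull of a basis and its negative. In particular its proper faces are simplices.*

*Proof.* A $V_A$-orbit is an isometric copy of $V_A$, and it is $R$-dense in $X_A$ for some $R$. So pairwise intersecting balls in $V_A$ have a common point once their radii are increased by $R$. By rescaling, $R$ can be replaced by any positive number, and by compactness it can be replaced by $0$. Now apply Nachbin's theorem. ∎

## 3. A dichotomy for central directions

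Fix a nontrivial flat $A$, and put $H=C(A)$ and $V=V_A$. We work in $X_A$. The group $H/A$ acts geometrically on the proper geodesic space $\bar X=X_A/V$, whose metric is $\bar d(x,y)=\min_a d(x,y+a)$.

For $\lambda\in D_A$ define
$$q_\lambda(x,y)=\inf_{a\in V}\big(d(x,y+a)-\lambda(a)\big).$$
This function is $H$-invariant and satisfies the triangle inequality, but it need not be symmetric. We have $q_0=\bar d$, $|q_\lambda|\le d$, and
$$q_\lambda(x+a,y+b)=q_\lambda(x,y)+\lambda(b-a).$$

For a flat $B\ge A$ put
$$\Sigma_B(\lambda)=\{f\in D_B:f|_A=\lambda\}.$$
Let $h\in H$ have infinite order modulo $A$. As $f$ ranges over $\Sigma_{A\times\langle h\rangle}(\lambda)$, the values $f(h)$ fill an interval. Denote its maximum by $m_\lambda(h)$. Its length is
$$w_\lambda(h)=m_\lambda(h)+m_\lambda(h^{-1}).$$

**Lemma 3.1.** *There is $x\in X_A$ with $q_\lambda(x,h^{\pm n}x)=n\,m_\lambda(h^{\pm1})$ for all $n\ge0$ and all $\lambda$. Consequently $q_\lambda(y,h^ny)/n\to m_\lambda(h)$ for every $y$.*

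*Proof.* Let $x$ be the restriction to $V$ of an element of $X_{A\times\langle h\rangle}$. Then $d(x,h^nx+a)=\|nh+a\|$ for $n\in\mathbb Z$. By Hahn–Banach, $m_\lambda(h)=\inf_a(\|h+a\|-\lambda(a))$. Changing the base point changes $q_\lambda(x,h^nx)$ by a bounded amount. ∎

**Definition.** An extreme point $v$ of $D_A$ is

* *thin* if there is a homomorphism $\varphi:H\to\mathbb R$ such that $\Sigma_B(v)=\{\varphi|_B\}$ for every flat $B\ge A$;
* *full* if $\dim\Sigma_B(v)=\operatorname{rk}B-\operatorname{rk}A$ for every flat $B\ge A$.

Since $v$ is extreme and nonzero, $\Sigma_B(v)$ is a proper face of $D_B$. Recall that a point of $D_A$ is *exposed* if it is the unique maximizer of a linear function. All vertices of a polytope are exposed.

**Theorem 3.2.** *Suppose $H/A$ contains a Morse element. Then every exposed point of $D_A$ is thin or full. At most one pair $\pm v$ of exposed points is not thin.*

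*Proof.* Let $v$ be exposed. Choose a unit vector $z\in V$ such that $v$ is the only element of $D_A$ with $v(z)=1$. Then $\|sz-a\|-s\to-v(a)$ as $s\to\infty$. Write $q=q_v$. From
$$q(x,y)\le d(x,y+sz)-s\le d(x,y+a)+\|sz-a\|-s$$
we obtain
$$q(x,y)=\lim_{s\to\infty}\big(d(x,y+sz)-s\big).\tag{1}$$

The function $\rho(x,y)=\frac12(q(x,y)+q(y,x))$ descends to an invariant pseudometric on $\bar X$, with $\rho\le\bar d$. By the definition of $q$,
$$2\rho(p,y)\le d(p,y+sz)+d(p,y-sz)-2s.\tag{2}$$
Let $Q$ be the metric quotient of $(\bar X,\rho)$. A *fibre* will mean a fibre of $\bar X\to Q$.

**Step 1: the fibres have the following three properties.**

*(i) The distance from $x$ to the fibre of $y$ is $\rho(x,y)$, and it is attained.*

Choose lifts with $q(x,y)=q(y,x)=r$, where $r=\rho(x,y)$. Given $\varepsilon>0$, equation (1) shows that for large $s$ the balls
$$B(x,r+\varepsilon),\quad B(y+sz,s),\quad B(y-sz,s)$$
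meet pairwise. By (2), a common point lies over the fibre of $y$. Let $\varepsilon\to0$ and use properness.

It follows from (i) that $Q$ is geodesic. It also follows that closed balls of $Q$ are images of closed balls of $\bar X$, so **$Q$ is proper**.

*(ii) Any two points of a fibre are joined by a geodesic of $\bar X$ lying in that fibre.*

Choose lifts with $d(x,y)=\bar d(x,y)=2l$. Write $q(x,y)=2r=-q(y,x)$, so that $|r|\le l$. By (1), for large $s$ the balls
$$B(x,l),\quad B(y,l),\quad B(x+sz,s-r+\varepsilon),\quad B(x-sz,s+r+\varepsilon)$$
meet pairwise. A common point $p$ is a midpoint of $x$ and $y$, and $\rho(x,p)\le\varepsilon$ by (2). Letting $\varepsilon\to0$ gives a midpoint in the fibre. Fibres are complete, so (ii) follows.

*(iii) If $v'\ne\pm v$ is exposed, then every fibre for $v$ meets every fibre for $v'$.*

Let $z'$ be a unit vector exposing $v'$. Then $\|z\pm z'\|<2$, since otherwise some $f\in D_A$ would equal both $v$ and $\pm v'$. For any $x,y$ and large $s$, the four balls $B(x\pm sz,s)$ and $B(y\pm sz',s)$ therefore meet pairwise. Apply (2) to a common point.

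**Step 2: either $Q$ is bounded or the fibres are uniformly bounded.**

Suppose neither holds. By (i), the Hausdorff distance between two fibres is their distance in $Q$. By cocompactness, every fibre is then unbounded.

Let $u\in H/A$ be Morse, fix $x\in\bar X$, and put $x_\pm=u^{\pm n}x$. There are $c,L>0$ with $cn\le\bar d(x,x_\pm)\le Ln$. Put $r=\rho(x,x_+)=\rho(x,x_-)$. We construct a path from $x_-$ to $x_+$, of length at most $14Ln$, that stays at distance at least $cn/10$ from $x$.

If $r\ge cn/10$, first follow a geodesic of length $4Ln$ from $x_-$ inside its fibre. Then use (i) to reach the fibre of $x_+$ by a geodesic of length at most $2Ln$. Finally go to $x_+$ inside that fibre, by a geodesic of length at most $8Ln$. The first and last pieces stay at distance at least $r$ from $x$. The middle piece stays at distance at least $Ln$.

If $r<cn/10$, choose a fibre $\Phi$ at distance exactly $cn/10$ from $x$. Join $x_-$ and $x_+$ to $\Phi$ by geodesics of length at most $cn/5$, and join their endpoints by a geodesic inside $\Phi$.

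Such detours contradict the Morse property, by the following standard argument. Put $N=280L/c$. Consider paths from $x_-$ to $x_+$ made of subpaths of the detour and of geodesic shortcuts. Charge $1$ per unit length for the former and $N$ for the latter. Choose such a path whose cost is at most $14Ln$ and within $1$ of the infimum. It is an $(N,1)$-quasi-geodesic. Its shortcuts have total length at most $cn/20$, so it stays at distance at least $cn/20$ from $x$. But a path from $x_-$ to $x_+$ in a fixed neighbourhood of $\langle u\rangle x$ passes within bounded distance of $x$. For large $n$ this is a contradiction.

**Step 3: if $Q$ is bounded, then $v$ is thin.**

Being proper, $Q$ is compact. It therefore carries a probability measure $\mu$ invariant under all isometries. For $y,y'\in X_A$, the function $p\mapsto q(p,y')-q(p,y)$ is $2$-Lipschitz for $\rho$, so it descends to $Q$. Put
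$$\beta(y,y')=\int_Q\big(q(p,y')-q(p,y)\big)\,d\mu(p).$$
Then $\beta$ is $H$-invariant, and $\beta(y,y'')=\beta(y,y')+\beta(y',y'')$. Hence $\varphi(h)=\beta(y,hy)$ is a homomorphism. It extends $v$, and $|\varphi|\le\tau$ because $|\beta|\le d$. So $\varphi|_B\in\Sigma_B(v)$ for every flat $B\ge A$. Since $\rho$ is bounded, Lemma 3.1 gives $w_v=0$. Thus $\Sigma_B(v)$ is a single point.

**Step 4: if the fibres are uniformly bounded, then $v$ is full.**

By (i), $\bar d-\rho$ is bounded. Lemma 3.1 gives
$$w_v(h)=2m_0(h)=2\operatorname{dist}(h,V).$$
By homogeneity and continuity, for every $b\in V_B$ the interval $\{f(b):f\in\Sigma_B(v)\}$ has length $2\operatorname{dist}(b,V)$. This is positive for $b\notin V$, so $v$ is full.

In this case (iii) shows that the space $Q$ belonging to any exposed $v'\ne\pm v$ is bounded. All such $v'$ are therefore thin. ∎

*Proof of Theorem C.* By Straszewicz's theorem, $D_A$ is the closed convex hull of its exposed points, so these span $V^*$. An element of the kernel is annihilated by every thin point, hence by all exposed points except at most one pair $\pm v$. The kernel therefore has rank at most one. ∎

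## 4. Commutators and Steiner symmetrization

**Lemma 4.1.** *Suppose $C(A)/A$ is virtually free, and the images of $h,k\in C(A)$ freely generate a free group of rank two. Put $h_n=h^nkh^{-n}k^{-1}$. There is a constant $c$ such that*
$$|m_\lambda(h_n^{\pm1})-n\,w_\lambda(h)|\le c\qquad(n\ge1,\ \lambda\in D_A).$$

*Proof.* Take $x$ from Lemma 3.1 for $h$, and write $\ell(u)=q_\lambda(x,ux)$. The space $\bar X$ is quasi-isometric to a tree, and $\langle h,k\rangle$ is undistorted in it. So there is $c_0$ with the following property: if $u_1u_2$ is a reduced word in $h,k$, then every path in $\bar X$ from $x$ to $u_1u_2x$ passes within $c_0$ of $u_1x$.

Thus a geodesic in $X_A$ from $x$ to $u_1u_2x+a$ passes within $c_0$ of some point $u_1x+b$, and
$$d(x,u_1u_2x+a)\ge d(x,u_1x+b)+d(x,u_2x+a-b)-2c_0.$$
Subtract $\lambda(a)$ and take the infimum. Together with the triangle inequality, this gives
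$$\ell(u_1)+\ell(u_2)-2c_0\le\ell(u_1u_2)\le\ell(u_1)+\ell(u_2).$$

Apply this to the $4j$ syllables of $h_n^{\pm j}$. We have $\ell(h^n)+\ell(h^{-n})=n\,w_\lambda(h)$ and $|\ell(k^{\pm1})|\le d(x,kx)$. Dividing by $j$ and letting $j\to\infty$ proves the lemma with $c=8c_0+2d(x,kx)$. ∎

Let $E$ be a finite-dimensional affine space and $\Sigma\subset E\times\mathbb R$ a convex body. Its *Steiner symmetral* $\operatorname{St}\Sigma$ is obtained by translating each vertical chord until its midpoint lies in $E\times\{0\}$. It is a convex body of the same volume. The operation is continuous on bodies with nonempty interior, since it is monotone and commutes with dilations about points of $E\times\{0\}$.

In the coordinates $f\mapsto(f|_A,f(h_n)/2n)$, Lemma 4.1 says that
$$D_{A\times\langle h_n\rangle}\longrightarrow\operatorname{St}D_{A\times\langle h\rangle},\tag{3}$$
with uniform convergence of the chords over $D_A$.

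**Lemma 4.2.** *If $\Sigma$ and $\operatorname{St}\Sigma$ are simplices with nonempty interior, then $\Sigma$ has a vertical edge.*

*Proof.* Reflection in $E\times\{0\}$ permutes the vertices of $\operatorname{St}\Sigma$. It fixes a hyperplane, so the permutation is a single transposition. The two exchanged vertices project to a vertex of the common image of $\Sigma$ and $\operatorname{St}\Sigma$ in $E$. The chord of $\Sigma$ over this vertex has positive length and is a face. ∎

**Proposition 4.3.** *Let $A_0\le A$ be flats and let $t\in D_{A_0}$ be full. Suppose $C(A)$ contains $A\times F\times F'$ with finite index, where $F,F'$ are nonabelian free groups. Let $h\in F$ and $h'\in F'$ be nontrivial, and put $B=A\times\langle h\rangle\times\langle h'\rangle$.*

*In the coordinates $(f|_A,f(h),f(h'))$, the set $\Sigma_B(t)$ is a simplex with one edge parallel to the $f(h)$-axis and one parallel to the $f(h')$-axis. These two edges are disjoint.*

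*Proof.* Let $E$ be the affine space of extensions of $t$ to $A$. For nontrivial $u\in F$ and $u'\in F'$, write
$$\Sigma(u,u')=\Sigma_{A\times\langle u\rangle\times\langle u'\rangle}(t)\subset E\times\mathbb R\times\mathbb R.$$
The flat $A\times\langle u\rangle\times\langle u'\rangle$ has finite index in its centralizer. So $\Sigma(u,u')$ is a simplex by Corollary 2.3. It has nonempty interior because $t$ is full.

Let $\operatorname{St}$ and $\operatorname{St}'$ denote symmetrization in the first and second real coordinates. The centralizer of $A\times\langle u'\rangle$ is virtually free modulo this flat. By (3), $\operatorname{St}\Sigma(u,u')$ is a limit of simplices $\Sigma(u_n,u')$, rescaled in the first real coordinate. A limit of simplices that has nonempty interior is a simplex. Hence $\operatorname{St}\Sigma(u,u')$ is a simplex, and likewise so is $\operatorname{St}'\Sigma(u,u')$.

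Put $\Sigma=\Sigma(h,h')$. Lemma 4.2 provides the two edges. Moreover, by continuity, $\operatorname{St}'\operatorname{St}\Sigma$ is a limit of rescalings of the simplices $\operatorname{St}'\Sigma(h_n,h')$. So it too is a simplex.

Suppose the two edges share a vertex. They span a triangular face $\Theta$ with two sides parallel to the axes. This face is the whole preimage of a vertex of the image of $\Sigma$ in $E$. Both symmetrizations act fibrewise over $E$, so $\operatorname{St}'\operatorname{St}\Theta$ is a face of $\operatorname{St}'\operatorname{St}\Sigma$.

However, $\Theta$ is a right triangle, $\operatorname{St}\Theta$ is an isosceles triangle with base parallel to the first axis, and $\operatorname{St}'\operatorname{St}\Theta$ is a rhombus. A rhombus is not a face of a simplex. ∎

## 5. Garside elements give full points

Call $G$ *weakly Garside* if it acts freely by automorphisms, with finitely many orbits, on a lattice $L$ with finite intervals, and $L$ has an automorphism $\Delta$ commuting with $G$ such that:

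* $x<\Delta x$ for all $x$;
* for all $x,y$ there is $r$ with $y\le\Delta^rx$;
* some power $\Delta^e$, $e\ge1$, acts as an element $z\in G$.

For a Garside group, take $L=G$ with the prefix order, and let $\Delta$ be right multiplication by the Garside element. For a vertex group of a Garside groupoid of finite type, take the morphisms issuing from that vertex; see [DDGKM]. The last condition holds because conjugation by $\Delta$ permutes the finitely many simple elements. The element $z$ is central and may be replaced by any positive power.

**Lemma 5.1.** *A weakly Garside group acts geometrically on an injective space in such a way that the point $t\in D_{\langle z\rangle}$ with $t(z)=\tau(z)$ is full.*

*Proof.* Put $\delta(x,y)=\min\{r\in\mathbb Z:y\le\Delta^rx\}$ and $d(x,y)=\max(\delta(x,y),\delta(y,x))$. Then $d$ is a metric whose balls are the finite intervals $[\Delta^{-r}x,\Delta^rx]$.

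If finitely many balls satisfy $d(x_i,x_j)\le r_i+r_j$, then $\bigvee_i\Delta^{-r_i}x_i$ lies in all of them. Since balls are finite, infinite families also have common points. Thus $d$ is the metric of a locally finite Helly graph, as in [HO]. By [CCGHO, Theorem 6.3], a geometric action on such a graph extends to a geometric action on its injective hull. The hull contains $L$ isometrically.

Put $\ell(b)=\lim\delta(x,b^nx)/n$. On any flat $B\ni z$, this extends to a sublinear function on $V_B$ with
$$\ell(b+sz)=\ell(b)+es,\qquad\|b\|=\max(\ell(b),\ell(-b)).$$
Every linear function $f\le\ell$ belongs to $\Sigma_B(t)$. By Hahn–Banach, the values of these functions at $b$ fill $[-\ell(-b),\ell(b)]$. If this interval is a point, then $b-(\ell(b)/e)z$ has norm zero, so $b\in\mathbb Rz$. Hence $\dim\Sigma_B(t)=\operatorname{rk}B-1$. ∎

For example, $F_2\times F_2\times\mathbb Z$ is not weakly Garside, since Proposition 4.3 would give a triangle with two disjoint edges. By contrast, the product of $\mathbb Z$ with a right-angled Artin group without induced squares is Garside [HH].

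## 6. Mapping class groups

Assume $\chi(S)<0$, and suppose $G_0\times K$ acts geometrically on an injective space. Then $K$ is finitely generated. By Lemma 2.2(a), its centralizer $G_0\times Z(K)$ acts geometrically on an injective space with the same translation lengths. In particular the centre $Z(K)$ is finitely generated. Passing to finite index, we may work with
$$G=G_0\times\mathbb Z^m.$$
Fullness depends only on translation lengths. So if $G_0\times K$ is weakly Garside, the conclusion of Lemma 5.1 holds for $G$, after replacing $z$ by a power.

Choose $p\ge1$ so that $G_0$ contains the $p$-th power of every mapping class. For a multicurve $M$, let $A_M$ be the flat generated by $\mathbb Z^m$ and the twists $T_\alpha^p$, where $\alpha$ is a component of $M$ or of $\partial S$. Call the components of $\operatorname{int}(S)\setminus M$ *pieces*, and regard them as punctured surfaces.

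A mapping class commutes with $T_\alpha^p$ exactly when it fixes $\alpha$. A subgroup of finite index in the stabilizer of $M$ is a central extension of $\prod_Y\operatorname{PMod}(Y)$, taken over the pieces $Y$, by the group of twists about $M\cup\partial S$ [FM, §§3.3, 3.6]. This has three consequences.

**(M1)** If $P$ is a pants decomposition, then $A_P$ has finite index in its centralizer. Hence every $D_{A_M}$ is a polytope, being a projection of a cross-polytope.

**(M2)** If exactly one piece is not a pair of pants, then $C(A_M)/A_M$ contains a Morse element, because pseudo-Anosov elements are Morse [Be].

**(M3)** Suppose the only pieces other than pants are two four-holed spheres, containing essential curves $\alpha$ and $\alpha'$ respectively. Then $C(A_M)$ contains a product $A_M\times F\times F'$ with finite index, where $F\ni T_\alpha^p$ and $F'\ni T_{\alpha'}^p$ are nonabelian free groups.

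For (M3), recall that the pure mapping class group of a four-punctured sphere is freely generated by the twists about two curves meeting twice. Take such a pair in each of the two pieces, including $\alpha$ and $\alpha'$. They generate commuting free subgroups of $\operatorname{Mod}(S)$, which we intersect with $G_0$.

**Proposition 6.1.** *Suppose a multicurve $M_0$, possibly empty, has a piece of positive genus and Euler characteristic at most $-4$. If $A_0\le A_{M_0}$ is nontrivial, then $D_{A_0}$ has no full point.*

*Proof.* Suppose $t$ is full. Enlarge $M_0$ to a multicurve $M$ whose only piece other than pants is a four-holed torus. To do so, cut the given piece along nonseparating curves until it has genus one, cut off surplus holes, and cut everything else into pants.

Choose nonseparating curves $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ that cut this torus into a cyclic chain of four pants, and number them cyclically. Put $P=M\cup\{\alpha_1,\dots,\alpha_4\}$ and $\Sigma=\Sigma_{A_P}(t)$. Use the coordinates $f|_{A_M}$ and $f(T_{\alpha_i}^p)$ on $\Sigma$.

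Cutting the torus along $\alpha_2$ and $\alpha_4$ gives two four-holed spheres, containing $\alpha_1$ and $\alpha_3$. The same holds with the two pairs exchanged. By (M3) and Proposition 4.3, the simplex $\Sigma$ has edges $E_1,\dots,E_4$, where $E_i$ is parallel to the $f(T_{\alpha_i}^p)$-axis, and
$$E_1\cap E_3=\varnothing.$$
Their directions are linearly independent, so they form a forest.

Fix $i\in\{2,4\}$ and put $A=A_{M\cup\{\alpha_i\}}$. The restriction map $\Sigma\to\Sigma_A(t)$ is the projection along the three edges $E_j$, $j\ne i$. In barycentric coordinates, it adds up the coordinates in each component of the forest formed by these three edges.

Let $\Lambda$ be the component containing $E_1$. The face spanned by $\Lambda$ is therefore the whole preimage of a vertex $v$ of $\Sigma_A(t)$. Since $\Sigma_A(t)$ is a face of $D_A$, the point $v$ is a vertex of $D_A$. Moreover, $\dim\Sigma_{A_P}(v)$ is the number of edges of $\Lambda$. This is positive, so $v$ is not thin.

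The curve $\alpha_i$ does not separate the torus. By (M2) and Theorem 3.2, $v$ is full. Hence $\Lambda$ has three edges.

Thus both $E_1\cup E_2\cup E_3$ and $E_1\cup E_4\cup E_3$ are connected. Since $E_1$ and $E_3$ are disjoint, each of $E_2$ and $E_4$ joins $E_1$ to $E_3$. All four edges then lie in one tetrahedron. This contradicts the independence of their directions. ∎

### Proof of Theorem A, except for closed genus two

If $g\ge3$, let $\gamma$ be a nonseparating curve. If $g=2$ and $n\ge3$, let $\gamma$ cut off a pair of pants. In both cases there is exactly one piece $Y$ other than pants. It has genus at least two, and $\chi(Y)\le-4$. Put $A=A_{\{\gamma\}}$.

We claim that every homomorphism $\varphi:C(A)\to\mathbb R$ kills $T_\gamma^p$. Let $\Gamma$ be the pure mapping class group of $Y$ with its boundary circles restored. It has finite abelianization, because the genus is at least two [Ko]. The preimage $\Gamma'$ of $G_0$ under $\Gamma\to\operatorname{Mod}(S)$ has finite index in $\Gamma$ and maps into $C(A)$. A boundary twist $T$, which is central in $\Gamma$, maps to $T_\gamma$. Pull $\varphi$ back to $\Gamma'$ and transfer it to $\Gamma$. The resulting homomorphism is zero, and its value on $T^p$ is $[\Gamma:\Gamma']\,\varphi(T_\gamma^p)$. This proves the claim.

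Some vertex $t$ of $D_A$ has $t(T_\gamma^p)\ne0$, so it is not thin. By (M2) and Theorem 3.2 it is full. This contradicts Proposition 6.1. ∎

### Proof of Theorem B

(1)⇒(3). If (3) fails and $(g,n)\ne(2,1)$, then $g\ge1$ and $\chi(S)\le-4$. Subgroups of finite index in $\operatorname{PMod}(\operatorname{int}S)$ have finite centre. So a power of the central element $z$ lies in $A_\varnothing$. Lemma 5.1 now contradicts Proposition 6.1 with $M_0=\varnothing$.

(3)⇒(2). This follows from known isomorphisms. In these cases a subgroup of finite index in $\operatorname{Mod}(S)$ embeds with finite index in $\mathbb Z^k\times\mathcal A$ or $\mathbb Z^k\times\mathcal A/Z(\mathcal A)$, where $\mathcal A$ is a braid group or the Artin group of type $D_4$. See [So] for genus zero and one. Closed genus two reduces to the six-punctured sphere by the Birman–Hilden theorem [FM, §9.4]. Exponent sum embeds a nontrivial $\mathcal A$ with finite index in $\mathcal A/Z(\mathcal A)\times\mathbb Z$. Finally, $\mathbb Z^k\times\mathcal A$ is a Garside group.

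(2)⇒(1) is immediate from the definition. ∎

## 7. The closed surface of genus two

Let $S$ be closed of genus two, and suppose $G=\operatorname{Mod}(S)$ acts geometrically on an injective space. Statements (M1) and (M2) apply with $p=1$ and $m=0$. We use the braid, chain and lantern relations [FM].

Let $\alpha_1,\alpha_2,\alpha_3$ be a pants decomposition by nonseparating curves, with twists $T_1,T_2,T_3$. Scale the metric so that $\tau(T_i)=1$. The dual ball $D$ of $\langle T_1,T_2,T_3\rangle$ is an octahedron. Mapping classes realize all permutations of the three curves, so $D$ is invariant under permutations of the coordinates $f(T_i)$. By Theorem 3.2, the vertex $1$ of $D_{\langle T_1\rangle}=[-1,1]$ is thin or full.

**Case 1: it is thin.** Let $\varphi$ be its homomorphism. Choose a curve $\beta$ disjoint from $\alpha_1$ that meets each of $\alpha_2,\alpha_3$ once. The braid relations and $(T_2T_\beta T_3)^4=T_1^2$ give $\varphi(T_2)=\varphi(T_3)=\frac16$. So the vertices of $D$ are $\pm f_1,\pm f_2,\pm f_3$, where
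$$f_1=(1,\tfrac16,\tfrac16),\quad f_2=(\tfrac16,1,\tfrac16),\quad f_3=(\tfrac16,\tfrac16,1).$$

The centralizer of $A=\langle T_1,T_2\rangle$ is virtually free modulo $A$. By (3) and Corollary 2.3, the symmetral $\operatorname{St}D$ in the third coordinate is a limit of octahedra. It therefore has at most six vertices. Four of them lie over the corners of the parallelogram $D_A$. By symmetry the other two lie over $0$. Hence the vertical chord of $D$ through $0$ is strictly longer than every other vertical chord.

But $e=f_3-\frac17(f_1+f_2)$ is vertical. The chords through $0$ and $f_3$ are
$$\{se:|s|\le\tfrac79\}\quad\text{and}\quad\{f_3-se:0\le s\le\tfrac{14}9\}.$$
They have equal length, a contradiction.

**Case 2: it is full.** Then three vertices of $D$ have first coordinate $1$. By symmetry all coordinates of all vertices are $\pm1$. The vertices must therefore be
$$\pm(1,1,-1),\quad\pm(1,-1,1),\quad\pm(-1,1,1).$$
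So $D_{\langle T_1,T_2\rangle}$ is a square. By Theorem 3.2 its vertex $(1,-1)$ is full, and its vertex $(1,1)$ is thin, with a homomorphism $\varphi$ satisfying $\varphi(T_3)=-1$.

The lantern relation in $S\setminus(\alpha_1\cup\alpha_2)$ expresses $T_1^2T_2^2$ as a product of $T_3$, a second nonseparating twist $T_3'$, and a separating twist $T_\delta$. The argument above also gives $\varphi(T_3')=-1$. Hence $\varphi(T_\delta)=6$.

The dual ball of $\langle T_1,T_2,T_\delta\rangle$ is an octahedron, invariant under exchanging the first two coordinates. Its vertices are therefore
$$\pm(1,1,6),\quad\pm(1,-1,a),\quad\pm(1,-1,-a)$$
for some $a>0$. Project it to $D_{\langle T_1,T_\delta\rangle}$ by forgetting the second coordinate. A vertex of the image with a single preimage $f$ is thin, by Theorem 3.2. The braid and chain relations in the one-holed torus containing $\alpha_2$ then give
$$f(T_\delta)=12f(T_2).$$
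This applies to $f=(1,-1,-a)$, so $a=12$. Since $12>6$, it also applies to $f=(1,-1,12)$, and gives $12=-12$. This contradiction completes the proof of Theorem A. ∎
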